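\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\def\P{\mathbb{P}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Sing}{sing}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\gr}{gr}

\title[A sharp regularity bound for threefolds]{A sharp Castelnuovo-Mumford regularity bound for Cohen-Macaulay threefolds with finitely many non-Du Bois points}
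\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14N05, 14B05, 13D02}
\keywords{Castelnuovo-Mumford regularity, generic projection, threefold, Du Bois singularity, Fitting ideal}

\begin{document}

\begin{abstract}
Let $X\subseteq\P^r$ be a non-degenerate normal projective threefold of degree $d$ and codimension $e$ which is Du Bois outside a finite set. We show that the Eisenbud-Goto bound $\reg(X)\leq d-e+1$ holds if $X$ is locally Cohen-Macaulay, and that $\reg(X)\leq d-e+2$ in general. Niu and Park proved the second inequality for rational singularities. We also obtain $\reg(X)\leq d-e+4$ for normal fourfolds with finitely many non-rational points. The proofs separate the complicated fibers of a generic projection by derivatives of determinants, whose degrees we lower by means of twisted canonical forms.
\end{abstract}

\maketitle

\section{Introduction}

\noindent All varieties in this paper are irreducible and defined over $\C$. Consider a non-degenerate projective variety $X\subseteq\P^r$, with degree $d$ and codimension $e\geq 1$. Its \emph{Castelnuovo-Mumford regularity} $\reg(X)$ is the least $m$ such that $H^i(\P^r,\mathcal I_X(m-i))=0$ for every $i>0$. A subscheme of $\P^r$ is called \emph{$m$-normal} if every section of $\sO(m)$ on it is the restriction of a form of degree $m$. Thus, for $m\geq0$, we have $\reg(X)\leq m+1$ exactly when $X$ is $m$-normal and $\sO_X$ is $m$-regular.

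Eisenbud and Goto \cite{EG} conjectured that
$$
\reg(X)\leq d-e+1.
$$
This is a theorem for curves \cite{GLP}, for smooth surfaces \cite{P}, \cite{L1}, and for several classes of singular surfaces \cite{Ni}. Smooth threefolds with $r\geq 9$ and with $r=5$ are treated in \cite{R} and \cite{Kw2}. Kwak \cite{Kw1} obtained the bounds $d-e+2$ for all smooth threefolds and $d-e+5$ for all smooth fourfolds. On the other hand, McCullough and Peeva \cite{MP} disproved the conjecture, and one of their examples is a threefold in $\P^5$ singular along a curve. One would therefore like to know which singularities a threefold may have without violating the bound.

The closest earlier work is that of Niu and Park \cite{NP}. Their main theorem gives $\reg(X)\leq d-e+2$ for threefolds with rational singularities. For normal Cohen-Macaulay Du Bois threefolds they prove the conjectured bound when $e=2$, and $\reg(X)\leq d-e+3+\binom{e+1}{3}$ in general. Our first result gives the conjectured bound for all these threefolds, in every codimension. Moreover, the Du Bois condition is needed only at general points of the singular curves. Here and below, Cohen-Macaulay means locally Cohen-Macaulay.

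\begin{theorem}\label{main}
Let $X\subseteq\P^r$ be a non-degenerate normal Cohen-Macaulay projective threefold of degree $d$ and codimension $e$. If $X$ is Du Bois outside a finite set, then
$$
\reg(X)\leq d-e+1.
$$
\end{theorem}

Threefolds of minimal degree show that the bound is sharp. The theorem covers every Cohen-Macaulay threefold with isolated singularities, whatever their multiplicities. Without the Cohen-Macaulay hypothesis we fall short of the conjecture by one.

\begin{theorem}\label{main2}
Let $X\subseteq\P^r$ be a non-degenerate normal projective threefold of degree $d$ and codimension $e$. If $X$ is Du Bois outside a finite set, then $\reg(X)\leq d-e+2$.
\end{theorem}

In particular, the bound of Niu and Park holds for all normal threefolds with isolated singularities. We do not know whether $d-e+1$ holds in the generality of Theorem \ref{main2}. The method also applies in dimension four.

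\begin{theorem}\label{main3}
Let $X\subseteq\P^r$ be a non-degenerate normal projective fourfold of degree $d$ and codimension $e$. If $X$ has rational singularities outside a finite set, then $\reg(X)\leq d-e+4$.
\end{theorem}

We start from Lazarsfeld's construction \cite{L1}, applied to a general projection $\pi\colon X\to\P^4$. It yields the conjectured bound when all fibers of $\pi$ are $2$-normal. Otherwise the usual remedy, due to Greenberg and Kwak (see \cite{Kw1}) and used in \cite{NP}, is to add generators of $\pi_*\sO_X$. Each generator of degree $j$ raises the bound by $j-2$. In our situation neither their number nor their degrees are bounded.

We instead keep only the generators of degree at most two, and study the cokernel, which has finite length. It is annihilated by a determinantal ideal of small regularity; this use of determinants goes back to \cite{GLP}. Derivatives of the determinants annihilate the higher graded pieces of the cokernel (Lemma \ref{derivative}). Since differentiation lowers degrees, the total loss is one, and Theorem \ref{main2} follows.

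Most of the work lies in removing this loss. At a fiber made of four collinear smooth points, the geometry of trisecant lines allows one further differentiation (Proposition \ref{smoothtype}). At a fiber through a singular point, the failure of $2$-normality itself forces $\omega_X(2)$ to have many sections, and a general one produces determinants of smaller degree (Proposition \ref{singtype}). Both arguments build on the description of the fibers in \cite{NP}.

\medskip

Section \ref{detsec} develops the determinantal method. Section \ref{singsec} constructs canonical forms from singular points. Section \ref{fibersec} analyzes the fibers which are not $2$-normal, and Section \ref{proofsec} proves the three theorems.

\section{Regularity of Determinantal Ideals}\label{detsec}

\noindent In this section $X\subseteq\P^r$ is a non-degenerate normal projective variety of dimension $n\geq3$ and codimension $e\geq 2$. We put $c:=d-e-1$ and assume:
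\begin{equation}\tag{$\star$}\label{K}
\begin{gathered}
X\text{ is Cohen-Macaulay outside a finite set, and}\\
H^i(X,\omega_X(t))=0\text{ for all } i>0,\ t>0.
\end{gathered}
\end{equation}

Let $\pi\colon X\to P:=\P^{n+1}$ be the projection from a general center $\Lambda=\{y_0=\cdots=y_{n+1}=0\}$, and let $V$ be the span of the remaining $e-1$ coordinates. The fiber over $y\in P$ is $X_y=X\cap L_y$, where $L_y\simeq\P^{e-1}$ contains $\Lambda$. Set
$$
B:=\pi_*\sO_X,\qquad F_k:=\bigoplus_{j=0}^kS^jV\otimes\sO_P(-j).
$$
Let $B_k$ be the image of $F_k\to B$, and let $Q_k:=B/B_k$. Then $Q_k\otimes\C(y)$ is the cokernel of $H^0(\sO_{L_y}(k))\to H^0(\sO_{X_y}(k))$. Fix $N\geq3$ with $B_N=B$, and put $F:=F_N$ and $E:=\ker(F\to B)$. The sheaf $E$ is reflexive, and it is free at $y$ if $X$ is Cohen-Macaulay along $X_y$.

Consider a summand $F'=\bigoplus_j V_j\otimes\sO_P(-j)$ of $F$ which contains $F_1$, where $V_j\subseteq S^jV$. Denote by $K'$, $B'$, $Q'$ the kernel, image and cokernel of $F'\to B$. With $F'':=F/F'$, there is an exact sequence
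$$
0\longrightarrow K'\longrightarrow E\longrightarrow F''\longrightarrow Q'\longrightarrow0.
$$
Define $G':=(E^*/F''^*)(-2)$, so that $K'=G'^*(-2)$. This sheaf is locally free wherever $E$ is free and $Q'=0$. Dualizing $0\to E\to F\to B\to0$ gives
\begin{equation}\label{Gseq}
0\longrightarrow F'^*(-2)\longrightarrow G'\longrightarrow\pi_*\omega_X(n)\longrightarrow0.
\end{equation}
Hence $G'$ has rank $\rho:=\rank F'$ and first Chern class
$$
c':=c+\sum_{j\geq3}(j-2)\dim V_j.
$$
Let $I'\subseteq\sO_P$ be the ideal such that $I'(c')$ is the image of $\wedge^\rho G'\to(\wedge^\rho G')^{**}=\sO_P(c')$. Locally it is generated by the determinants of the maps $E\to\sO_P^\rho\oplus F''$ whose second component is the given one. In particular, $I'=\Fitt^0(Q')$ wherever $E$ is free. For $F'=F_k$ we write $G_k$ and $I_k$. Note that $c'=c$ for $k=1,2$.

The first assertion below is Lazarsfeld's computation \cite[Lemma 2.1]{L1}, without the assumption $Q'=0$.

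\begin{lemma}\label{regG}
The sheaf $G'$ is $0$-regular. If $\dim\Supp Q'\leq1$, then every $\wedge^jG'$ is $0$-regular and $I'$ is $c'$-regular. If in addition $G'$ is $(-1)$-regular, then $I'$ is $(c'-\rho)$-regular.
\end{lemma}

\begin{proof}
By (\ref{K}) and (\ref{Gseq}), $H^i(G'(-i))=0$ for $0<i<n$. By Serre duality, $H^n(G'(-n-t))$ and $H^{n+1}(G'(-n-t))$ are dual to the cokernel and the kernel of
\begin{equation}\label{restr}
H^0(F'(t))\longrightarrow H^0(\sO_X(t)).
\end{equation}
This map is onto for $t=0$ and injective for $t=1$. So $G'$ is $0$-regular.

It follows that $G'$ has a resolution whose $i$-th term is a sum of copies of $\sO_P(-i)$ (see \cite[Section 1.8]{L2}). Suppose that $\dim\Supp Q'\leq1$, and tensor the resolution with a $0$-regular sheaf $H$. The higher homology of the resulting complex is supported in dimension at most one, so a chase shows that $G'\otimes H$ is $0$-regular. Thus the tensor powers of $G'$ and their summands $\wedge^jG'$ are $0$-regular. The kernel of $\wedge^\rho G'\to I'(c')$ is supported in dimension at most one, so $I'(c')$ is $0$-regular too. For the last assertion, argue in the same way with $G'(-1)$.
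\end{proof}

We next work on the chart $y_0=1$ and identify sheaves with modules over $R:=\C[y_1,\ldots,y_{n+1}]$. The following lemma is proved by moving the center $\Lambda$. It is related to the Borel-fixedness of generic initial ideals and to Green's partial elimination ideals \cite{G2}.

\begin{lemma}\label{derivative}
We have $I'B\subseteq B'$. If $F'\subseteq F_k$ and $j\geq k+1$, then every partial derivative of order at most $j-k-1$ of a local section of $I'$ annihilates $B_j/B_{j-1}$.
\end{lemma}

\begin{proof}
Let $h\in R$ be the determinant of a map $E\to R^\rho\oplus F''$ as above. Fix $u\in V$ and $v\in\C^{n+1}$, and consider the projections given by $y+tuv$. On an affine neighborhood $T\subseteq\mathbb A^1$ of $t=0$, their centers miss $X$ and all their fibers are $N$-normal. Let $\widetilde R$, $\widetilde F$, $\widetilde F'$, $\widetilde F''$, $\widetilde B$ be obtained by tensoring with $\C[T]$, where $y_i$ now acts on $\widetilde B$ as $y_i+tuv_i$. Then $\widetilde F\to\widetilde B$ is onto, its kernel $\widetilde E$ is reflexive, and $\widetilde E/t\widetilde E=E$.

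By duality for finite maps,
$$
\Ext^1_{\widetilde R}(\widetilde E,\widetilde R)\simeq\Ext^2_{\widetilde R}(\widetilde B,\widetilde R)\simeq\Ext^2_R(B,R)\otimes\C[T],
$$
since the last two modules are the same cohomology module of the dualizing complex of the ring $\widetilde B$. This module has no $t$-torsion, so $\widetilde E^*\to E^*$ is onto. Our map therefore lifts to a map $\widetilde E\to\widetilde R^\rho\oplus\widetilde F''$ with the natural second component, and its determinant $\tilde h(y,t)$ may be normalized so that $\tilde h(y,0)=h$. The adjugate map is defined where $\widetilde E$ is free, and it extends by reflexivity. Hence $\tilde h\widetilde B$ lies in the image of $\widetilde F'$. Setting $t=0$ gives the first assertion.

If $F'\subseteq F_k$, we obtain in $B\otimes\C[T]$ an identity
$$
\tilde h(y+tuv,t)\,u^{k+1}=\sum_w g_w(y+tuv,t)\,w,\qquad g_w\in\widetilde R,
$$
where $w$ runs over the monomials of degree at most $k$ in a basis of $V$. Compare the coefficients of $t^i$. On the right the coefficient lies in $B_{k+i}$. On the left it is congruent to $\frac1{i!}(\partial_v^ih)u^{k+i+1}$ modulo $B_{k+i}$. The powers $u^{k+i+1}$ span $S^{k+i+1}V$, and the $\partial_v^i$ span the partial derivatives of order $i$. So these derivatives of $h$ annihilate $B_{k+i+1}/B_{k+i}$, and hence all later quotients. The Leibniz rule gives the result for all local sections of $I'$.
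\end{proof}

For the rest of this section, assume that $F_2\subseteq F'\subseteq F_k$ and that $Q'$ has finite support, contained in the chart $y_0=1$. Filter $Q'$ by the images of the $B_j$ for $j\geq k+1$. The graded pieces are $\gr_{k+1}=B_{k+1}/B'$ and $\gr_j=B_j/B_{j-1}$ for $j>k+1$. We regard them as vector spaces, each the direct sum of its stalks. Let $M_m\subseteq Q'$ be the image of the polynomials on $\mathbb A^r$ of degree at most $m$, and let $\gr M_m\subseteq\bigoplus_j\gr_j$ be its associated graded space.

\begin{definition}
A point $y\in\Supp Q'$ is \emph{$s$-separated} if every class in $(\sO_P/I')_y$ is represented by a polynomial in $R$ of degree at most $s$ which lies in $I'_z$ for all other $z\in\Supp Q'$.
\end{definition}

\begin{proposition}\label{criterion}
In this situation the following hold:
\begin{enumerate}[\indent$(1)$]
\item If $m\geq c'+1$ and $\gr M_m=\bigoplus_j\gr_j$, then $\reg(X)\leq m+1$.
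\item If $y$ is $s$-separated, then $\gr M_{s+k+1}$ contains $(\gr_j)_y$ for all $j$.
\item $\reg(X)\leq c'+k+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The natural map $(\wedge^{\rho-1}G')(-c')\to G'^*$ is an isomorphism outside a finite set. So $K'$ is $(c'+2)$-regular by Lemma \ref{regG}. Consequently $B'$ and $B$ are $m$-regular, and $H^0(F'(m))\to H^0(B'(m))$ is onto. Since $M_m=Q'$, the variety $X$ is $m$-normal.

(2) The stalk $(\gr_j)_y$ is spanned by classes $\varphi w$, where $\varphi\in R$ and $w$ is a monomial of degree at most $j$ in a basis of $V$. Put $D:=(\partial/\partial y_1)^{j-k-1}$ and choose $\psi\in R$ with $D\psi=\varphi$. Take $g$ of degree at most $s$ with $g-\psi\in I'_y$ and $g\in I'_z$ at the other points $z$ of $\Supp Q'$. By Lemma \ref{derivative}, the class of $(Dg)w$ in $\gr_j$ is $\varphi w$ at $y$ and zero elsewhere. The degree of $(Dg)w$ is at most $s+k+1$.

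(3) The ideal $I'$ is $c'$-regular and has finite colength, so every point of $\Supp Q'$ is $(c'-1)$-separated. Apply (1) and (2) with $m=c'+k$.
\end{proof}

For $F'=F_2$, part (3) gives $d-e+2$. The next lemma saves one degree. It requires no control on $\eta$ away from $y$.

\begin{lemma}\label{gain}
Let $F'=F_2$ and $y\in\Supp Q_2$. If some $\eta\in H^0(G_2(-1))$ has no zero in a punctured neighborhood of $y$, then $y$ is $(c-2)$-separated.
\end{lemma}

\begin{proof}
Exterior multiplication by $\eta$, followed at the last step by the map to the determinant, defines a complex $\mathcal C_\rho\to\cdots\to\mathcal C_0$ with
$$
\mathcal C_0=\sO_P(c-2),\qquad \mathcal C_i=(\wedge^{\rho-i}G_2)(i-2)\quad(1\leq i\leq\rho).
$$
Its zeroth homology is $(\sO_P/I)(c-2)$ for an ideal $I\subseteq I_2$. By Lemma \ref{regG}, $H^i(\mathcal C_i)=0$ for $i>0$. Hence $H^0(\sO_P(c-2))$ surjects onto the hypercohomology group $\mathbb H^0(\mathcal C)$.

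The complex is exact wherever $G_2$ is free and $\eta\neq0$. So in the derived category it is the direct sum of a complex supported at $y$ and a complex supported away from $y$. The group $\mathbb H^0$ of the first summand is $(\sO_P/I)_y$. Each element of this stalk is therefore represented by a form of degree $c-2$ which lies in $I$ at all other points.
\end{proof}

\section{Canonical Forms and Du Bois Singularities}\label{singsec}

\noindent In this section $X\subseteq\P^r$ is a normal projective threefold which is Du Bois outside a finite set. We show that a singular point of large Loewy length gives rise to many sections of $\omega_X(1)$ and $\omega_X(2)$.

Fix $p\in X$ with maximal ideal $\fm$. Take a log resolution $f\colon Y\to X$ such that $\fm\cdot\sO_Y=\sO_Y(-\Phi)$ is invertible. Let $\Delta$ be the sum of the exceptional prime divisors which map onto curves. For an integer $s\geq0$ put
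$$
\omega_s:=f_*\sO_Y(K_Y+\Delta-s\Phi)\subseteq\omega_X.
$$

\begin{lemma}\label{vanishing}
If $\omega_s\subseteq\mathcal N\subseteq\omega_X$ is a coherent subsheaf, then $H^i(\mathcal N(t))=0$ for $i>0$ and $t>s$. In particular, $X$ satisfies $(\ref{K})$.
\end{lemma}

\begin{proof}
A normal threefold is Cohen-Macaulay outside a finite set. By \cite[Theorem 1.1]{KSS}, a normal Cohen-Macaulay variety is Du Bois if and only if $f_*\omega_Y(\operatorname{Exc}f)=\omega_X$, where $\operatorname{Exc}f$ is the reduced exceptional divisor. So $\omega_X/\omega_s$ has finite length, and we may assume that $\mathcal N=\omega_s$.

Let $\Delta'$ be the sum of $\Delta$ and $s$ general members of the free linear system $|f^*\sO_X(1)(-\Phi)|$. Then $\omega_s(t)\simeq f_*\omega_Y(\Delta')\otimes\sO_X(t-s)$. The Ambro-Fujino vanishing theorem \cite[Theorem 1.1]{F} says that, for a reduced simple normal crossing divisor $\Delta'$, every ample twist of $f_*\omega_Y(\Delta')$ has no higher cohomology.
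\end{proof}

Suppose now that $X$ is Cohen-Macaulay at $p$, and let $J=(a_1,a_2,a_3)$ be a reduction of $\fm$. Write $A:=\sO_{X,p}/J$, and let $\fn$ be its maximal ideal. There is an isomorphism of $A$-modules $\omega_{X,p}/J\omega_{X,p}\simeq A^\vee$, where ${}^\vee$ denotes the $\C$-dual. The local step in the next proof is a residue argument of Brian\c{c}on-Skoda type, in the spirit of \cite{LT}.

\begin{proposition}\label{forms}
The following hold:
\begin{enumerate}[\indent$(1)$]
\item For $k=2,3$, the map $H^0(\omega_X(4-k))\to A^\vee\to(\fn^k)^\vee$ is onto.
\item There is a finite set $S$ such that, for $p\in X_{\Sing}\setminus S$, the threefold $X$ is Cohen-Macaulay at $p$ and $\fn^3=0$ for every choice of $J$.
\end{enumerate}
\end{proposition}

\begin{proof}
We claim that $(\omega_3)_p\subseteq J\omega_{X,p}$. The map of germs $(a_1,a_2,a_3)\colon(X,p)\to(\C^3,0)$ is finite and flat, and the trace identifies $\omega_{X,p}$ with $\Hom(\sO_{X,p},\omega_{\C^3,0})$. Thus $\eta\in J\omega_{X,p}$ if and only if $\operatorname{Tr}(b\eta)$ vanishes at $0$ for all $b\in\sO_{X,p}$. As $\omega_3$ is a submodule, it suffices to show that $\operatorname{Tr}(\eta)=h\,da_1\wedge da_2\wedge da_3$ satisfies $h(0)=0$ for every $\eta\in(\omega_3)_p$.

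The normalized blow-ups of $J$ and $\fm$ coincide. This space is finite over the blow-up of $\C^3$ at $0$, and its exceptional prime divisors appear on $Y$ as components of $\Phi$, not of $\Delta$. Hence $\eta/a_1^3$ is regular in codimension one over the chart with coordinates $a_1,a_2/a_1,a_3/a_1$. Its trace
$$
\frac{h}{a_1}\,da_1\wedge d(a_2/a_1)\wedge d(a_3/a_1)
$$
is then regular, so $h(0)=0$. This proves the claim.

(1) Since $\fm^k\omega_{3-k}\subseteq\omega_3$, the kernel $\mathcal N$ of $\omega_X\to(\fn^k)^\vee$ contains $\omega_{3-k}$. Lemma \ref{vanishing} gives $H^1(\mathcal N(4-k))=0$.

(2) Fix a log resolution $f_0\colon Y_0\to X$ with reduced exceptional divisor $\Delta_0$. Let $S$ consist of the non-Cohen-Macaulay points, the non-Du Bois points, and the images of the strata of $\Delta_0$ which are contracted to points. For $p\notin S$, obtain $f$ from $f_0$ by blow-ups over $p$. The centers of the new divisors are not strata of $\Delta_0$, so their discrepancies for $(Y_0,\Delta_0)$ are nonnegative. Hence $\omega_0=f_{0*}\omega_{Y_0}(\Delta_0)=\omega_X$ near $p$. By the claim, $\fn^3$ annihilates the faithful module $A^\vee$.
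\end{proof}

\section{Exceptional Fibers of a Generic Projection}\label{fibersec}

\noindent Throughout this section $X$ is a non-degenerate normal projective threefold of codimension $e\geq2$ which is Du Bois outside a finite set. We keep the notation of Section \ref{detsec}, so $P=\P^4$, and we put
$$
Z:=\Supp Q_2=\{y\in P\mid X_y\text{ is not $2$-normal}\}.
$$
The following facts hold for a general projection of any normal threefold.

\begin{proposition}[{\cite[Propositions 3.9, 4.1 and 4.2]{NP}}]\label{NPfibers}
\leavevmode
\begin{enumerate}[\indent$(1)$]
\item Only finitely many fibers contained in $X_{\reg}$ fail to be $2$-normal, and each of these consists of four reduced collinear points.
\item A fiber through $p\in X_{\Sing}$ is supported at $p$, apart from finitely many fibers which contain in addition one reduced point of $X_{\reg}$.
\item For $p\in X_{\Sing}$, the equations of $L_{\pi(p)}$ generate a reduction of the maximal ideal of $\sO_{X,p}$.
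\end{enumerate}
\end{proposition}

In (3), three general linear combinations of the equations already generate a reduction. We say that $y\in Z$ has \emph{smooth type} if $X_y\subseteq X_{\reg}$, and \emph{singular type} otherwise.

\begin{lemma}\label{supports}
The set $Z$ is finite, and $\dim\Supp Q_1\leq1$. If $X$ lies on a fourfold of minimal degree in $\P^r$, then $Z=\emptyset$.
\end{lemma}

\begin{proof}
A fiber supported at one point of $X_{\Sing}\setminus S$ is $2$-normal by Proposition \ref{forms} (2). So $Z$ is finite by Proposition \ref{NPfibers}. Over a general plane in $P$, the map $\pi$ is a general projection of a smooth curve. Its fibers have length at most two, so the plane misses $\Supp Q_1$.

Let $W\supseteq X$ be a fourfold of minimal degree. It is arithmetically Cohen-Macaulay and $2$-regular, and it misses a general $\Lambda$. Hence every $W\cap L_y$ is finite and $1$-normal, and so is its subscheme $X_y$.
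\end{proof}

\begin{proposition}\label{smoothtype}
Suppose that $e\geq3$ and that $y\in Z$ has smooth type. Then the following hold:
\begin{enumerate}[\indent$(1)$]
\item The stalk $(Q_2)_y$ has length one and is spanned by $u^3$ for some $u\in V$. Moreover, $I_1\subseteq\fm_y^2$.
\item The sheaf $\sO_P/I_1$ has a section supported at $y$ which is represented by an element of $\fm_y\setminus\fm_y^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $X_y=\{x_1,\ldots,x_4\}$, and represent the points by vectors with $y_0=1$. Choose $u\in V$ taking distinct values on them. A hat will denote the affine cone.

(1) As $X_y$ is reduced, $\pi(X)$ has four smooth analytic branches $g_i=0$ at $y$. We first check that they are transversal. The space $P=\{L\supseteq\Lambda\}$ is a general translate in the Grassmannian of $(e-1)$-planes. Stratify the locus of those $L$ which meet $X$ in exactly four reduced collinear smooth points. By Kleiman's theorem \cite{Kl}, $P$ is transversal to the stratum $\Sigma$ through $L_y$.

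The tangent space of the Grassmannian at $L_y$ is $\Hom(\widehat L_y,\C^{r+1}/\widehat L_y)$. View $\xi_i:=dg_i$ as a linear form on $\C^{r+1}/\widehat L_y$. The covectors $\xi_i\otimes x_i$ vanish on $T\Sigma$, because the four points persist along $\Sigma$. If $\sum\lambda_i\xi_i=0$, then $\sum\lambda_i\xi_i\otimes x_i$ also vanishes on $TP$, so it is zero. In particular $\sum\lambda_iu(x_i)\xi_i=0$. Iterating and using the Vandermonde determinant, we get $\lambda_i=0$ for all $i$. Thus $g_1,\ldots,g_4$ are local coordinates.

Near $y$ we have $B=\bigoplus_i\sO_P/(g_i)$. Let $u_i\in\sO_P$ lift the restriction of $u$ to the $i$-th branch. At a point lying on exactly $l$ branches, $B$ is generated by $1,u,\ldots,u^{l-1}$, and
$$
g_i\prod_{j\neq i}(u-u_j)=0\quad\text{in }B,
$$
where $i$ and $j$ run over those branches. The case $l=4$ gives the assertion on $Q_2$. Since $\dim Q_1\otimes\C(y)=2$, we also have $I_1=\Fitt^0(Q_1)\subseteq\fm_y^2$.

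(2) Near $y$, the support of $Q_1$ lies in the union of the four axes $C_i:=\{g_j=0\text{ for }j\neq i\}$. Along $C_i\setminus\{y\}$, the case $l=3$ shows that $Q_1$ is cyclic and is annihilated by $g_j$ for $j\neq i$. So $g_j\in I_1$ there. If some axis $C_j$ is not contained in $\Supp Q_1$, it follows that $g_j\in I_1$ on a punctured neighborhood of $y$. Then $g_j$ defines the required section, since algebraic and analytic sections supported at $y$ coincide.

It remains to exclude the case where all four axes lie in $\Supp Q_1$. In this case each $C_i$ carries an arc of collinear triples of points of $X$. Let $\sT$ be the variety of ordered triples of distinct collinear points of $X_{\reg}$ whose line is not tangent to $X$ at any of them. Let $\sT_i$ be a component containing the $i$-th arc. Meeting $\Lambda$ is a Schubert condition of codimension four on lines, and the triples satisfying it map quasi-finitely to $\Supp Q_1$. By Kleiman's theorem, $\dim\sT_i=5$, and a general member of the arc lies in any dense open subset of $\sT_i$ fixed before $\Lambda$.

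Take $(z_1,z_2,z_3)\in\sT_i$, with line $\ell$ and linear relation $\sum\lambda_jz_j=0$. Let $T_j\subseteq\C^{r+1}/\widehat\ell$ be the three-dimensional image of the tangent space of $X$ at $z_j$. Differentiating the relation embeds the tangent space of $\sT_i$ in the kernel of the surjection
$$
T_1\oplus T_2\oplus T_3\longrightarrow T_1+T_2+T_3,\qquad(v_j)\longmapsto\sum\lambda_jv_j.
$$
So $\dim(T_1+T_2+T_3)\leq4$. Let $W_i$ be the closure of the union of the lines of $\sT_i$. At a general point of a general line $\ell$, the tangent space of $W_i$ lies in the span of $\ell$ and the $T_j$, which has projective dimension at most five. As $W_i$ meets $\Lambda$, we conclude that $\dim W_i=5$ and that its tangent space is constant along a general line of the family.

Now $W_i\cap\Lambda$ is a finite set of general points of $W_i$. Hence all lines of the four arcs pass through the point $o:=\langle X_y\rangle\cap\Lambda$. Two distinct $W_i$ would intersect in dimension at most four, and thus away from $\Lambda$. So all the $W_i$ equal a single variety $W$.

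Let $\Psi$ be the closure of the fiber of the Gauss map of $W$ through $o$. It is a linear space, because $o$ is general \cite[Theorem I.2.3]{Z}. It contains the lines of all four arcs. Its projection from $\Lambda$ is therefore a linear space containing the four axes, hence all of $P$. Since $o\in\Psi\cap\Lambda$, we get $\dim\Psi\geq5$, so $W=\Psi\simeq\P^5$. As $e\geq3$ and $X$ is non-degenerate, $\dim(X\cap W)\leq2$. But two points of a triple leave only finitely many choices for the third. Thus $\dim\sT_i\leq4$, a contradiction.
\end{proof}

We turn to the points of singular type, and \emph{assume for the rest of this section that $X$ is Cohen-Macaulay}. For $k=2,3$, sequence (\ref{Gseq}) gives
$$
U_k:=H^0(\omega_X(4-k))=H^0(G_k(1-k)).
$$
Define
$$
\tau_k(y):=\rank G_k-\dim\operatorname{coker}\big(U_k\to G_k(1-k)\otimes\C(y)\big).
$$
This function is lower semicontinuous on $P$. Where $G_k$ is free, it is the rank of the evaluation map. Denote its generic value by $\tau_k$.

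\begin{lemma}\label{localrank}
Let $p\in X_{\Sing}$ and $y=\pi(p)$. Let $a_1,a_2,a_3,a$ be linear equations of $L_y$ such that $J=(a_1,a_2,a_3)$ is a reduction at $p$. For $A=\sO_{X,p}/J$ put $h_k:=\dim\fn^k/\fn^{k+1}$. Let $\epsilon\in\{0,1\}$ be the number of points of $X_y$ other than $p$. Then
$$
\tau_k(y)\geq h_k-\epsilon\qquad(k=2,3).
$$
\end{lemma}

\begin{proof}
Put $q:=\dim Q_k\otimes\C(y)$. Since $E$ is locally free, the fiber of $G_k$ at $y$ has dimension $\rank G_k+q$. This fiber surjects onto $A^\vee/aA^\vee=(0:_Aa)^\vee$. By Proposition \ref{forms} (1), $U_k$ surjects onto the dual of $(0:_Aa)\cap\fn^k$. So the evaluation map has rank at least
$$
\dim\ker(\fn^k\xrightarrow{\,a\,}\fn^k)=\dim\fn^k/a\fn^k=h_k+\dim\fn^{k+1}/a\fn^k.
$$
On the other hand, $A/aA$ is the local ring of $X_y$ at $p$, and polynomials of degree at most $k$ span it modulo $\fn^{k+1}$. Hence
$$
q\leq\dim\fn^{k+1}(A/aA)+\epsilon\leq\dim\fn^{k+1}/a\fn^k+\epsilon.
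$$
As $\tau_k(y)$ is the rank of the evaluation map minus $q$, the lemma follows.
\end{proof}

\begin{lemma}\label{genericrank}
If $e\geq3$, $\tau_2\geq3$ and $\tau_3\geq4$, then $\tau_2\geq4$.
\end{lemma}

\begin{proof}
Let $\Pi\simeq\P^e$ be a general linear subspace, and represent the points of $\Gamma:=X\cap\Pi$ by vectors $\gamma\in\C^{e+1}$. A section $\eta\in U_k$ has Poincar\'e residues $\eta_\gamma\in\C$ with respect to three equations of $\Pi$. For a linear form $a$ on $\Pi$ with no zero on $\Gamma$, put
$$
\phi_a(\eta):=\sum_{\gamma\in\Gamma}\frac{\eta_\gamma}{a(\gamma)}\,\gamma^k\in S^k\C^{e+1}.
$$
We claim that $\tau_k=\dim\phi_a(U_k)$ for general $\Pi$ and $a$.

Since $\Lambda$ is general, we may take for $\Pi$ the span of $\Lambda$ and a general line $l\subseteq P$. Choose general coordinates $a,b$ on $l$, put $t=a/b$, and normalize $b(\gamma)=1$. By (\ref{Gseq}), $\eta$ is a rational section of $F_k^*(-k-1)$. Its value on a monomial $w\in S^jV$ is a rational section of $\sO_P(j-k-1)$. On $l$ this section has at most simple poles, at $t=a(\gamma)$, with residues $\eta_\gamma w(\gamma)$ up to a common constant. As its degree is negative, it equals
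$$
\sum_\gamma\frac{\eta_\gamma w(\gamma)}{t-a(\gamma)},
$$
and this function vanishes to order at least $k+1-j$ at infinity. The vanishing says that $\phi_a(\eta)$ annihilates all forms of degree $k$ divisible by $a$. The value at $t=0$ is $-\phi_a(\eta)(wb^{k-j})$. So $\phi_a$ and evaluation at $t=0$ have the same kernel, which proves the claim.

Suppose that $\tau_2=3$. Then there are $\gamma_1,\gamma_2,\gamma_3\in\Gamma$ whose residue functionals on $U_2$ are independent. The set $\Gamma$ is in linearly general position and $e\geq3$, so some linear form $a_0$ vanishes at exactly these three points of $\Gamma$. Put $a_s:=a_0+sa$ with $a$ general. As $s\to0$, the tensor $s\phi_{a_s}(\eta)$ tends to $\sum_{i=1}^3\eta_{\gamma_i}\gamma_i^2/a(\gamma_i)$. Hence the three-dimensional spaces $\phi_{a_s}(U_2)$ tend to $\langle\gamma_1^2,\gamma_2^2,\gamma_3^2\rangle$.

The cubic tensors all of whose contractions lie in this limit form the space $\langle\gamma_1^3,\gamma_2^3,\gamma_3^3\rangle$. By semicontinuity, for general $s$ the cubic tensors with all contractions in $\phi_{a_s}(U_2)$ form a space of dimension at most three. This space contains $\phi_{a_s}(U_3)$, because the contraction of $\phi_{a_s}(\eta)$ with a linear form $v$ is $\phi_{a_s}(v\eta)$. This contradicts $\tau_3\geq4$.
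\end{proof}

We can now verify the hypothesis of Lemma \ref{gain}.

\begin{proposition}\label{singtype}
Suppose that $e\geq3$ and that $y\in Z$ has singular type. Then a general $\eta\in H^0(G_2(-1))$ has no zero in a punctured neighborhood of $y$.
\end{proposition}

\begin{proof}
It is enough to show that
\begin{equation}\label{ranks}
\tau_2(y)\geq3\quad\text{and}\quad\tau_2\geq4.
\end{equation}
Indeed, $\Omega:=\{z\notin Z\mid\tau_2(z)\geq3\}$ then contains a punctured neighborhood of $y$, and $\tau_2(z)\geq4$ outside a subset of dimension at most three. So $\{(z,\eta)\in\Omega\times U_2\mid\eta(z)=0\}$ has dimension at most $\dim U_2$, and a general $\eta$ has finitely many zeros in $\Omega$.

Let $p$ be the singular point in $X_y$. We use the notation of Lemma \ref{localrank}.

\smallskip
\noindent\emph{Case 1: $X_y$ is supported at $p$.} Since $X_y$ is not $2$-normal, $\fn^3(A/aA)\neq0$. So $p$ belongs to the finite set $S$, and we may take $a_1,a_2,a_3,a$ to be general linear forms through $p$. By Green's hyperplane restriction theorem \cite{G1}, if a standard graded algebra has dimension at most three in degree three, then its quotient by a general linear form vanishes in that degree. Thus $h_3\leq3$ would give $\fn^3=a\fn^2+\fn^4$, and hence $\fn^3\subseteq aA$. Therefore $h_3\geq4$, and Macaulay's bound gives $h_2\geq3$. Lemma \ref{localrank} yields $\tau_2(y)\geq3$ and $\tau_3(y)\geq4$. Now (\ref{ranks}) follows from semicontinuity and Lemma \ref{genericrank}.

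\smallskip
\noindent\emph{Case 2: $X_y$ is the union of a scheme $X_y^p$ supported at $p$ and a reduced point $x$.} The line $px$ meets $\Lambda$, whereas a general $\Lambda$ misses all lines of a given family of dimension at most three. So $p$ lies on an irreducible curve $C\subseteq X_{\Sing}$, and $(p,x)$ avoids any proper closed subset of $C\times X$ fixed before $\Lambda$. In particular $p\notin S$, so $\fm^3$ vanishes on $X_y^p$. Thus $X_y^p$ is $2$-normal. As $X_y$ is not, every quadric containing $X_y^p$ contains $x$.

Take affine coordinates centered at $p$. Let $g=g_1+g_2+\cdots$ be a polynomial vanishing on $X$, split into homogeneous parts. Then $g_1+g_2$ vanishes on $X_y^p$, so $g_1(x)+g_2(x)=0$. Applying this to $vg$, where $v$ is linear with $v(x)=1$, gives $g_1(x)=0$. Hence the line $px$ meets $X$ at $p$ with multiplicity at least three. This is a closed condition, so it holds for all pairs of distinct points in $C\times X$. Since $X$ is non-degenerate, we conclude that at each $p'\in C$ the equations of $X$ have no linear terms, and that their quadratic terms vanish on the cone $W_{p'}$ over $X$ with vertex $p'$.

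The line $px$ is not contained in $X$. So $W_{p'}$ is a fourfold both for $p'=p$ and for general $p'\in C$. It has codimension $e-1$, and it is not of minimal degree by Lemma \ref{supports}. By Castelnuovo's classical bound, it lies on at most $\binom e2-1$ independent quadrics. At these points we therefore have
$$
h_2\geq\binom{e+1}2-\binom e2+1=e+1\geq4.
$$
Lemma \ref{localrank} gives $\tau_2(y)\geq3$. It also gives $\tau_2(\pi(p'))\geq4$ for general $p'\in C$, where $\epsilon=0$. This proves (\ref{ranks}).
\end{proof}

\section{Proofs of the Regularity Bounds}\label{proofsec}

\noindent The three theorems are clear for hypersurfaces, so we assume that $e\geq2$. Recall that $c=d-e-1$.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{vanishing} and \ref{supports}, Proposition \ref{criterion} applies with $F'=F_2$, $k=2$ and $c'=c$. It suffices to prove that
\begin{equation}\label{goal}
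\gr M_{c+1}=\bigoplus_{j\geq3}\gr_j.
\end{equation}
We may assume that $Z\neq\emptyset$.

Suppose first that $e\geq3$. By Proposition \ref{singtype} and Lemma \ref{gain}, every point of singular type is $(c-2)$-separated. So $\gr M_{c+1}$ contains all the stalks at these points, by Proposition \ref{criterion} (2).

Let $y$ have smooth type. By Proposition \ref{smoothtype} (1), the only nonzero stalk at $y$ is $(\gr_3)_y=\C\cdot u^3$. The ideal $I_1$ is $c$-regular by Lemmas \ref{regG} and \ref{supports}. Hence the section in Proposition \ref{smoothtype} (2), extended by zero, lifts to a polynomial $g$ of degree at most $c-1$. Some first partial derivative $\partial g$ is nonzero at $y$. At every other point $z$ of smooth type we have $g\in (I_1)_z\subseteq\fm_z^2$, so $\partial g$ vanishes at $z$. Thus $(\partial g)u^3$ has degree at most $c+1$, spans $(\gr_3)_y$, and has class zero at the other points of smooth type. Its components at the points of singular type already lie in $\gr M_{c+1}$. This proves (\ref{goal}).

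Suppose now that $e=2$. As in the proof of \cite[Theorem 1.2]{NP}, we use the following three facts. First, $X$ lies on no quadric, by Lemma \ref{supports}. Second, every threefold in $\P^5$ is linearly normal \cite[Proposition 5.3]{NP}. Third, $H^1(\sO_X)=0$. Indeed, every threefold in $\P^5$ is simply connected \cite[Corollary 5.3]{FL}, so $\operatorname{Pic}^0(X)$ has no torsion; and since $X$ is normal, $\operatorname{Pic}^0(X)$ is an abelian variety of dimension $h^1(\sO_X)$.

By the first two facts, (\ref{restr}) is injective for $t=2$ and onto for $t=1$. So $H^4(G_2(-5))=H^3(G_2(-4))=0$. By the third fact and Serre duality, $H^2(\omega_X)=0$, whence $H^2(G_2(-3))=0$. Finally, $H^1(G_2(-2))=0$ by (\ref{K}). Thus $G_2$ is $(-1)$-regular of rank three, and $I_2$ is $(c-3)$-regular by Lemma \ref{regG}. Every point of $Z$ is therefore $(c-2)$-separated, and (\ref{goal}) follows from Proposition \ref{criterion} (2).
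\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Lemmas \ref{vanishing} and \ref{supports} do not require $X$ to be Cohen-Macaulay. So Proposition \ref{criterion} (3), with $F'=F_2$ and $k=2$, gives $\reg(X)\leq c+3=d-e+2$.
\end{proof}

\begin{remark}
In the situation of Theorem \ref{main2}, the proof of Proposition \ref{criterion} (1) shows that $\sO_X$ is $(d-e)$-regular, as the conjecture predicts. Only the $(d-e)$-normality of $X$ remains undecided. The Cohen-Macaulay hypothesis of Theorem \ref{main} enters in Lemma \ref{localrank}, and in the use of Serre duality when $e=2$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main3}]
The fourfold $X$ is Cohen-Macaulay outside a finite set. For a resolution $f\colon Y\to X$, the subsheaf $f_*\omega_Y\subseteq\omega_X$ has finite colength. So (\ref{K}) holds by the vanishing theorem quoted in Lemma \ref{vanishing}.

Let $H\subseteq P=\P^5$ be a general hyperplane. Over $H$, the map $\pi$ is a general projection of a threefold with rational singularities. By \cite[Theorem 4.3 (1)]{NP}, all fibers of such a projection are $3$-normal, only finitely many fail to be $2$-normal, and each of those is the disjoint union of a $2$-normal scheme and a reduced point. Hence $H\cap\Supp Q_2$ is finite, and a general $w\in S^3V$ generates $Q_2$ at each of its points.

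Take $F':=F_2\oplus(\C w\otimes\sO_P(-3))$. The support of $Q'$ misses $H$, so it is finite. Proposition \ref{criterion} (3), with $k=3$ and $c'=c+1$, gives $\reg(X)\leq c+5=d-e+4$.
\end{proof}

\end{document}
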